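\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,boxed]{algorithm2e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kl}[2]{D(#1\,\|\,#2)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\title{Sample-Optimal Learning of Quantum Gibbs States at Any Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
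\maketitle

\begin{abstract}
We determine how many copies a polynomial-time algorithm needs to learn the Gibbs state of a local quantum Hamiltonian. The Hamiltonian acts on $n$ qubits, has known terms with unknown coefficients, and has an arbitrary interaction graph of bounded degree. At every constant temperature, our algorithm measures $O(n/\eps)$ copies, one at a time, and returns a Hamiltonian with the same terms whose Gibbs state is within $\eps$ in relative entropy. Hence $O(n/\eps^2)$ copies suffice for trace distance $\eps$, and this is optimal. The best earlier efficient bounds that we know of at arbitrary temperature follow from the work of Chen, Anshu and Nguyen on lattices, which gives $\wt O(n^2/\eps^2)$, and from that of Bakshi, Liu, Moitra and Tang and of Narayanan on general graphs, which gives polynomials whose degree grows with the inverse temperature. We also learn the coefficients to $\ell_2$ error $\eps$ from the optimal $O(n/\eps^2)$ copies. No decay of correlations is assumed.
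\end{abstract}

\section{Introduction}

Gibbs states describe quantum matter in thermal equilibrium, and they are the quantum counterpart of undirected graphical models. A general state on $n$ qubits has exponentially many parameters, while the Gibbs state of a local Hamiltonian has only $O(n)$. It is natural to ask whether such a state can be learned efficiently from a number of copies proportional to its number of parameters.

We use the standard model of Hamiltonian learning. We are given distinct non-identity Pauli strings $P_1,\dots,P_m$ on $n$ qubits. Each string acts on at most $k$ qubits, and each qubit is acted on by at least one and at most $d$ strings. For $\theta\in\R^m$, let
\[
H_\theta=\sum_{a=1}^m\theta_aP_a,\qquad \rho_\theta=\frac{e^{-H_\theta}}{\Tr e^{-H_\theta}}.
\]
The learner receives copies of $\rho=\rho_{\theta^*}$, where $\|\theta^*\|_\infty\le\beta$. Thus the inverse temperature $\beta$ is absorbed into the coefficients. Throughout, $k$, $d$ and $\beta>0$ are arbitrary constants, so $m=\Theta(n)$.

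A sequence of works \cite{AAKS21,HKT22,BLMT24,Nar24,CAN25} has shown how to estimate each coefficient to an additive error $\eta$. On lattices, $\wt O(\eta^{-2})\log n$ copies suffice at any temperature \cite{CAN25}. Our goal is to learn the \emph{state}: we want $\wh\theta$ such that $\rho_{\wh\theta}$ predicts every measurement on $\rho$. Pinsker's inequality relates the two goals through the bound
\[
\|\rho-\rho_{\wh\theta}\|_1\le\|H_{\theta^*}-H_{\wh\theta}\|\le m\eta .
\]
At low temperature, the factor $m$ cannot be removed. In an ordered ferromagnet, a field of strength $1/n$ at every site changes the weights of the two phases by a constant. An argument through entrywise accuracy therefore needs $\eta\approx\eps/n$, and hence about $n^2/\eps^2$ copies.

Bhattacharyya, Gayen, Price and Vinodchandran \cite{BGPV21} overcame a similar quadratic barrier for classical tree-structured distributions. They showed that the Chow-Liu algorithm works with far too few samples to estimate each edge weight to $\pm\eps/n$. Their analysis uses statistics that vanish exactly under the true model, and it removes the linear term from the KL divergence. A fluctuation of size $N^{-1/2}$ on an edge then costs only about $1/N$. We similarly remove the linear term for quantum Gibbs states, for which no factorization into local conditional distributions is available.

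\subsection{Our Contributions}

Write $\kl{\rho}{\rho'}=\Tr\rho(\log\rho-\log\rho')$. Our main result is the following.

\begin{theorem}\label{thm:main}
For $\eps,\delta\in(0,1/2)$, Algorithm~\ref{alg:main} measures $O(\frac m\eps\log\frac1\delta)$ copies of $\rho$, one at a time, and runs in quantum time $\mathrm{poly}(m,1/\eps,1/\delta)$. With probability at least $1-\delta$, its output satisfies
\[
\kl{\rho}{\rho_{\wh\theta}}+\kl{\rho_{\wh\theta}}{\rho}\le\eps
\qquad\text{and}\qquad
\|\wh\theta-\theta^*\|_2^2\le\eps .
\]
In particular, $O(\frac m{\eps^2}\log\frac1\delta)$ copies suffice for $\|\rho-\rho_{\wh\theta}\|_1\le\eps$.
\end{theorem}

The theorem covers critical points, ordered phases and expander graphs. A simple reduction from product distributions shows that it is tight for every list of terms.

\begin{theorem}\label{thm:lower}
For every list $P_1,\dots,P_m$ as above and every $\eps$ below a constant, learning $\rho$ to trace distance $\eps$ with probability $2/3$ requires $\Omega(m/\eps^2)$ copies. This holds even with joint measurements, unbounded time and arbitrary output states.
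\end{theorem}

We also obtain better bounds for the coefficients themselves. On general graphs at low temperature, the earlier polynomial-time algorithms \cite{BLMT24,Nar24} need a power of $1/\eps$ that grows with $\beta$.

\begin{corollary}\label{cor:coef}
In polynomial time and with probability $1-\delta$, one can learn $\theta^*$ to $\ell_2$ error $\eps$ from $O(m\eps^{-2}\log\frac1\delta)$ copies, and to $\ell_\infty$ error $\eps$ from $O((m+\eps^{-2})\log\frac m\delta)$ copies.
\end{corollary}

These results rest on a measurement that tests a guess $\theta$ against $\rho$ at all sites at once. Its mean determines the error in the guess to first order. Near the truth its covariance is bounded, even when $\rho$ has long-range correlations.

\begin{theorem}[Equilibrium Tester]\label{thm:tester}
There are constants $c,C>0$, a number $J=O(m)$, and a matrix $M\in\R^{J\times m}$ depending on $\theta^*$, such that $\|Mv\|_2\ge c\|v\|_2$ for all $v$ and the following holds. Given $N\ge m$ and a guess $\theta=\theta^*+e$ with $\|\theta\|_\infty\le\beta+1$, one can measure a single copy of $\rho$ to obtain $Y\in\R^J$ with:
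\begin{enumerate}
\item $\|Y\|_\infty\le C$.
\item $\|\E Y-Me\|_2\le C(\|e\|_4^2+\sqrt m/N)$.
\item $\E\,YY^\top\preceq C(1+\|e\|_2^2)I$.
\end{enumerate}
The measurement can be implemented to total variation error $\zeta$ in time $\mathrm{poly}(N,1/\zeta)$.
\end{theorem}

\begin{algorithm}[t]
\SetKwInOut{Input}{input}
\SetKwInOut{Output}{output}
\caption{Learning a Gibbs state. The constant $\eta$ is small and $C_*$ is large.}\label{alg:main}
\Input{Copies of $\rho$; the terms $P_1,\dots,P_m$; parameters $\eps,\delta$}
\Output{A coefficient vector $\wh\theta$}
$R\gets\lceil\log_2(C_*m/\eps)\rceil$, \ $N\gets2^R$, \ $\ell\gets\lceil\log(10/\delta)\rceil$\;
Compute a rough estimate $\theta_0$ and an approximate left inverse $W$ of $M$ (Lemma~\ref{lem:warm})\;
$\Pi\gets$ the Euclidean projection onto $\{\theta:\|\theta-\theta_0\|_\infty\le2\eta\}$\;
\For{$s\gets1$ \KwTo $R$}{
$\bar Y_s\gets$ the average outcome of the tester with guess $\theta_{s-1}$ on $N_s=\ell2^s$ fresh copies\;
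$\theta_s\gets\Pi(\theta_{s-1}-W\bar Y_s)$\;
}
\KwRet{$\wh\theta=\theta_R$}
\end{algorithm}

\subsection{Related Work}

Anshu, Arunachalam, Kuwahara and Soleimanifar \cite{AAKS21} proved that polynomially many copies determine a lattice Hamiltonian at any temperature, without an efficient algorithm. Haah, Kothari and Tang \cite{HKT22} gave an optimal algorithm for entrywise error at high temperature. They also proved an $\Omega(m/\eps^2)$ lower bound for $\ell_2$ error, which Corollary~\ref{cor:coef} matches. Bakshi, Liu, Moitra and Tang \cite{BLMT24} gave the first polynomial-time algorithm at every constant temperature, and Narayanan \cite{Nar24} reduced its exponent.

The closest work is that of Chen, Anshu and Nguyen \cite{CAN25}. They test the Kubo--Martin--Schwinger (KMS) condition using observables with a Gaussian filter. Their entrywise bound is nearly optimal on lattices, and has a weaker dependence on the accuracy on general graphs. Our KMS tests are a variant of theirs, equation~\eqref{eq:response} is a linearized form of their identifiability equation, and we use their algorithm at constant accuracy as a warm start. Our other tests check stationarity, an idea due to \cite{BAL19,QR19}. What we add is the dimension-free conditioning of the combined tests on every bounded-degree graph, a joint measurement with bounded covariance, and an estimator whose bias is small enough to learn the state.

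When correlations decay fast enough, the relative entropy is at most a constant times the squared $\ell_2$ error in the coefficients. In that regime, nearly linear copy bounds already follow from the works above. Rouz\'e and Stilck Fran\c{c}a \cite{RF24} obtain much smaller bounds in the weaker Wasserstein distance under transportation inequalities. Searching over a net of Hamiltonians needs no assumption on correlations, but takes exponential time. See \cite{AA24} for a survey.

For classical models, efficient and nearly optimal learners for trees were given in \cite{BGPV21,DP21}. Daskalakis, Kandiros and Yao \cite{DKY25} study efficient learning of Ising models in total variation, and also meet the loss in converting parameter error into distance at low temperature. Their graph is unknown, so their results and ours are not comparable. For a classical Hamiltonian, our KMS tests are weighted versions of the interaction screening equations of \cite{VMLC16}. Finally, the randomized truncation in our measurement is borrowed from unbiased Monte Carlo estimation \cite{RG15}.

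\section{Proof Overview}

In this section $\delta$ is constant, so the number of copies is $\Theta(N)$.

\subsection{Unbiased Errors Are Cheap}

Let $\Delta=H_{\wh\theta}-H_{\theta^*}$. The Golden--Thompson inequality gives
\[
\kl{\rho}{\rho_{\wh\theta}}=\log\Tr e^{\log\rho-\Delta}+\Tr\rho\Delta\le\Tr\rho\,(e^{-\Delta}-I+\Delta).
\]
As in the decomposition of KL divergence in \cite{BGPV21}, the right side has no linear term. Suppose that the errors in the coefficients have size $N^{-1/2}$. If they are aligned, $\Delta^2$ can be as large as $m^2/N$. If they are centered with covariance $O(1/N)\cdot I$, then $\E\Delta^2\preceq O(m/N)\cdot I$, whatever the state is. We can also afford a bias of $O(1/N)$ per coefficient. So we look for an estimator whose error is a martingale plus a second-order remainder.

\subsection{Testing Equilibrium}

We construct $O(m)$ quasi-local observables $Q_j(\theta)$ that have mean zero in $\rho_\theta$. For a KMS test, the mean stays nearly zero after we multiply by any distant operator. This plays the role of conditional independence and bounds the covariance.

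The tests must also detect every direction of error. The argument of \cite{CAN25} averages over time evolutions against a kernel with exponential tails. On an expander at low temperature, the light cone can grow faster than this kernel decays. We use a dichotomy to avoid the average. If $\Delta$ is far from commuting with $H_{\theta^*}$, in a norm weighted by $\rho$, then strictly local stationarity tests detect it. Otherwise time evolution barely moves $\Delta$, and the KMS tests detect it without averaging.

The tests overlap and do not commute. We split each into shells of increasing radius and measure a random family of disjoint shells. The shells decay faster than the volume grows, so reweighting the outcomes keeps them bounded.

\subsection{Removing the Bias}

Algorithm~\ref{alg:main} is a Newton iteration with a fixed approximate Jacobian. Each round shrinks the earlier error, adds centered noise, and adds a bias quadratic in the current error. The batch sizes double, so the total cost is within a factor of two of the last round.

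\subsection{Questions}

Our constants grow like an iterated exponential in $\beta$, and we have not optimized them. Can they be reduced to $e^{O(\beta)}$? A second question is whether the additive $m$ in the $\ell_\infty$ bound of Corollary~\ref{cor:coef} can be removed on all bounded-degree graphs. Finally, our measurements are adaptive and act jointly on nearby qubits. We do not know whether single-qubit measurements achieve the same rate.

\subsection{Organization}

Section~\ref{sec:prelim} collects background. Section~\ref{sec:test} proves Theorem~\ref{thm:tester}. Section~\ref{sec:coef} analyzes the error in the coefficients, and Section~\ref{sec:state} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:coef}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Notation and Preliminaries}\label{sec:prelim}

Constants, including those hidden in $O(\cdot)$ and $\lesssim$, depend only on $k,d,\beta$. The norm $\|\cdot\|$ is the operator norm. We write $H=H_{\theta^*}$ and $\dot X=\ii[H,X]$.

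Two qubits are adjacent if some $P_a$ acts on both. With $\Lambda=\max(2,kd)$, the ball $B(x,r)$ in this graph has at most $\Lambda^r$ qubits. We use two elementary consequences.

\begin{fact}\label{fact:schur}
Suppose the rows and columns of a matrix are labeled by sets of at most $k$ qubits, and each qubit lies in $O(1)$ labels. If each entry is $O(\Lambda^{-2r})$, where $r$ is the distance between its labels, then the absolute row and column sums are $O(1)$. Hence so is the operator norm.
\end{fact}

\begin{fact}\label{fact:local}
Suppose that for each qubit we are given $O(1)$ observables of norm $O(1)$, supported within constant distance of it. Then $O(\log\frac m\delta)$ copies suffice to estimate all their means to any constant accuracy with probability $1-\delta$.
\end{fact}

The first fact follows by summing a geometric series. For the second, split the observables into $O(1)$ classes with disjoint supports and apply Hoeffding's inequality.

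We need three real inner products on Hermitian operators:
\[
\ip X{X'}_\K=\Tr\rho^{1/2}X\rho^{1/2}X',\quad
\ip X{X'}_\B=\int_0^1\Tr\rho^sX\rho^{1-s}X'\,ds,\quad
\ip X{X'}_\rho=\operatorname{Re}\Tr\rho XX'.
\]
The first two are the KMS and Bogoliubov inner products. Comparisons of the following kind are classical; see \cite{DLS78}.

\begin{lemma}\label{lem:inner}
For every Hermitian $X$:
\begin{enumerate}
\item[(a)] $\|X\|_\K\le\|X\|_\B\le\|X\|_\rho\le\|X\|$.
\item[(b)] $\|X\|_\rho^2\le\|X\|_\B^2+\|\dot X\|_\B^2$.
\item[(c)] $\|\dot X\|_\B^2=\ip X{[H,[H,X]]}_\B=\Tr\rho[X,[H,X]]$.
\item[(d)] There is a Hermitian $\wt X$ with $\ip X\cdot_\K=\ip{\wt X}\cdot_\B$ and $\|X-\wt X\|_\B\le\|\dot X\|_\B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in an eigenbasis of $H$, with energies $E_y$ and Gibbs weights $p_y$, and put $\omega=E_y-E_z$. Each inner product is a weighted sum of $X_{yz}X'_{zy}$. The weights are $\sqrt{p_yp_z}$ times $1$, $\frac{\sinh(\omega/2)}{\omega/2}$ and $\cosh(\omega/2)$, respectively. Also $\dot X_{yz}=\ii\omega X_{yz}$. This gives (a), and (b) follows from $x\coth x\le1+x^2$. The second weight equals $(p_z-p_y)/\omega$, so each expression in (c) equals $\sum|X_{yz}|^2\omega(p_z-p_y)$. For (d), take $\wt X_{yz}=X_{yz}\frac{\omega/2}{\sinh(\omega/2)}$ and use $0\le1-x/\sinh x\le|x|$.
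\end{proof}

We also use three known theorems.

\begin{theorem}[Lieb--Robinson bound; see \cite{Has10}]\label{thm:LR}
For every $\mu>0$ there is $v_0=v_0(\mu,k,d,\beta)$ such that the following holds. If $\|\theta\|_\infty\le\beta+2$ and $A$ is a Pauli operator on qubit $x$, then for all $b$ and all real $t$,
\[
\|[P_b,e^{\ii H_\theta t}Ae^{-\ii H_\theta t}]\|\le2e^{v_0|t|-\mu\dist(x,\supp P_b)}.
\]
\end{theorem}

\begin{theorem}[Stahl \cite{Sta13}]\label{thm:stahl}
For Hermitian matrices $X$ and $G$, there is a compactly supported positive measure $\nu$ on $\R$ such that $\Tr e^{X-tG}=\int e^{-tx}\,d\nu(x)$ for all real $t$.
\end{theorem}

Stahl's theorem is usually stated for $G\succeq0$ and $t\ge0$. The form above follows by shifting $G$ and by analyticity.

\begin{theorem}[\cite{CAN25}]\label{thm:CAN}
For every constant $\eta>0$, there is a polynomial-time algorithm that measures $O_\eta(\log\frac m\delta)$ copies of $\rho$, one at a time, and outputs $\theta_0$ with $\|\theta_0-\theta^*\|_\infty\le\eta$ with probability $1-\delta$.
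\end{theorem}

Appendix~\ref{app:background} recalls the proof of Theorem~\ref{thm:CAN} in our notation.

\section{Testing Equilibrium}\label{sec:test}

\paragraph{Setup.}
Let $\gamma(t)=(2\pi\sigma^2)^{-1/2}e^{-t^2/(2\sigma^2)}$, where $\sigma\in(0,1]$ is a constant chosen in Lemma~\ref{lem:complete}. For a single-qubit Pauli operator $A$, put $A_\theta(t)=e^{\ii H_\theta t}Ae^{-\ii H_\theta t}$ and
\begin{equation}\label{eq:filter}
A_0(\theta)=\int\gamma(t)A_\theta(t)\,dt,\qquad
A_\pm(\theta)=\int\gamma(t\pm\ii/2)A_\theta(t)\,dt=\rho_\theta^{\mp1/2}A_0(\theta)\rho_\theta^{\pm1/2}.
\end{equation}
The last equality follows by shifting the contour. Note that $A_+^\dagger=A_-$ and $|\gamma(t\pm\ii/2)|=e^{1/(8\sigma^2)}\gamma(t)$.

Write $b\sim A$ if $P_b$ anticommutes with $A$. In that case $O_{A,b}=\ii P_bA$ is a Pauli string up to sign, and for fixed $A$ these strings are distinct. We use two families of Hermitian tests:
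\begin{align*}
\text{stationarity tests:}&\quad Q_a(\theta)=[H_\theta,[H_\theta,P_a]] &&(a\in[m]),\\
\text{KMS tests:}&\quad Q_{A,b}(\theta)=\ii\big(O_{A,b}A_-(\theta)-A_+(\theta)O_{A,b}\big)&&(b\sim A).
\end{align*}
Index them together by $j\in[J]$. The \emph{center} $x_j$ is any qubit of $P_a$ for a stationarity test, and the qubit of $A$ for a KMS test. Each qubit is the center of $O(1)$ tests. Let $r_{jb}=\dist(x_j,\supp P_b)$. When the argument $\theta$ is omitted, it is $\theta^*$.

By \eqref{eq:filter}, $\rho_\theta A_+(\theta)=A_-(\theta)\rho_\theta$. Hence for every operator $X$,
\begin{equation}\label{eq:kms}
\Tr\rho_\theta Q_{A,b}(\theta)X=\ii\Tr\rho_\theta O_{A,b}[A_-(\theta),X].
\end{equation}
Taking $X=I$ shows that the KMS tests have mean zero in $\rho_\theta$. So do the stationarity tests, because $\rho_\theta$ commutes with $H_\theta$.

Define $M_{jb}=\Tr\rho\,\partial_bQ_j(\theta^*)$, where $\partial_b=\partial/\partial\theta_b$. The derivative of $\rho_\theta$ at $\theta^*$ in direction $v$ is $\rho\Tr(\rho H_v)-\int_0^1\rho^sH_v\rho^{1-s}ds$. Differentiating $\Tr\rho_\theta Q_j(\theta)=0$ therefore gives
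\begin{equation}\label{eq:jac}
(Mv)_j=\ip{H_v}{Q_j}_\B .
\end{equation}

\subsection{Locality of the Tests}

Let $\theta^{j,r}$ be $\theta$ with all coordinates $b$ satisfying $r_{jb}>r$ set to zero. Then $Q_j(\theta^{j,r})$ is supported on $B(x_j,r+1)$.

\begin{lemma}\label{lem:locality}
If $\|\theta\|_\infty\le\beta+1$, then $\|Q_j(\theta)\|\lesssim1$ and
\[
\|\partial_bQ_j(\theta)\|\lesssim\Lambda^{-12r_{jb}},\qquad
\|\partial_b\partial_cQ_j(\theta)\|\lesssim\Lambda^{-3r_{jb}-3r_{jc}},\qquad
\|Q_j(\theta)-Q_j(\theta^{j,r})\|\lesssim\Lambda^{-11r}.
\]
For a KMS test $j=(A,b')$, the same bounds hold with $A_\pm$ in place of $Q_j$.
\end{lemma}
\begin{proof}
A stationarity test is a quadratic polynomial in the $O(1)$ coordinates with $r_{jb}\le2$, so the bounds are immediate. For a KMS test it suffices to treat $A_\pm$. The norm bound follows from \eqref{eq:filter}.

For $\|\theta\|_\infty\le\beta+2$, Duhamel's formula and Theorem~\ref{thm:LR} with $\mu=12\log\Lambda$ give
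\begin{equation}\label{eq:duhamel}
\|\partial_bA_\theta(t)\|\le|t|\sup_{|s|\le|t|}\|[P_b,A_\theta(s)]\|\le2|t|e^{v_0|t|}\Lambda^{-12r_{jb}}.
\end{equation}
Integrating against the Gaussian proves the first derivative bound. Summing it over the $b$ with $r_{jb}>r$ proves the truncation bound.

Every third partial derivative of $A_\theta(t)$ has norm at most $(2|t|)^3$, again by Duhamel's formula. So $\varphi(s)=\partial_bA_\pm(\theta+s\mathbf e_c)$ satisfies $\|\varphi\|\lesssim\Lambda^{-12r_{jb}}$ and $\|\varphi''\|\lesssim1$ on $[0,1]$. Taylor's theorem with step $\tau=\Lambda^{-6r_{jb}}$ gives
\[
\|\varphi'(0)\|\lesssim\Lambda^{-12r_{jb}}/\tau+\tau\lesssim\Lambda^{-6r_{jb}}.
\]
Exchange $b$ and $c$, and take the geometric mean of the two bounds.
\end{proof}

\begin{corollary}\label{cor:taylor}
If $\theta=\theta^*+e$ and $\|\theta\|_\infty\le\beta+1$, then $\|(\Tr\rho Q_j(\theta))_j-Me\|_2\lesssim\|e\|_4^2$.
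\end{corollary}
\begin{proof}
By Taylor's theorem and Cauchy--Schwarz, the $j$th coordinate has absolute value $\lesssim(\sum_b\Lambda^{-2r_{jb}}|e_b|)^2\lesssim\sum_b\Lambda^{-2r_{jb}}e_b^2$. Apply Fact~\ref{fact:schur}.
\end{proof}

\subsection{Soundness}

At the true parameter, the tests have bounded covariance.

\begin{lemma}\label{lem:sound}
For all $u\in\R^J$, $\|\sum_ju_jQ_j\|_\rho\lesssim\|u\|_2$. Consequently, $\sum_j\ip X{Q_j}_\B^2\lesssim\|X\|_\B^2$ for every Hermitian $X$.
\end{lemma}
\begin{proof}
By the triangle inequality, we may treat the two families separately.

\emph{KMS tests.} Let $j=(A,b)$ and $j'$ have centers at distance $L$. By \eqref{eq:kms}, $|\Tr\rho Q_jQ_{j'}|\le\|[A_-,Q_{j'}]\|$. If $L\ge4$, truncate both operators at radius $r=\lfloor L/2\rfloor-2$. The truncations have disjoint supports, so Lemma~\ref{lem:locality} bounds the commutator by $O(\Lambda^{-11r})=O(\Lambda^{-2L})$. For $L<4$ this bound is trivial. Now apply Fact~\ref{fact:schur}.

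\emph{Stationarity tests.} Here $\sum_au_aQ_a=-\ddot H_u$. By Lemma~\ref{lem:inner}(b), it suffices to bound $\|\dot G\|_\B^2$ for $G=\dot H_u$ and $G=\ddot H_u$. In both cases $G=\sum_au_aG_a$, where $G_a$ has norm $O(1)$ and is supported within constant distance of $P_a$. By Lemma~\ref{lem:inner}(c),
\[
\|\dot G\|_\B^2=\sum_{a,b}u_au_b\Tr\rho[G_a,[H,G_b]]\lesssim\|u\|_2^2,
\]
since for each $a$ only $O(1)$ of the commutators are nonzero.

For the consequence, take $u_j=\ip X{Q_j}_\B$. Then $\|u\|_2^2=\ip X{\sum_ju_jQ_j}_\B\lesssim\|X\|_\B\|u\|_2$ by Lemma~\ref{lem:inner}(a).
\end{proof}

\subsection{Completeness}

We next show that the tests respond to every error. We first need that local operators are not small in the KMS norm. Bounds of this type appear in \cite{AAKS21,CAN25}; a short proof suffices at constant temperature.

\begin{lemma}\label{lem:faithful}
If $X$ is Hermitian and supported on $S=B(x,1)$, then $\|X\|_\K\gtrsim\|X\|$.
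\end{lemma}
\begin{proof}
Assume $\|X\|=1$. Let $V$ be the sum of the terms of $H$ that meet $S$, so $\|V\|\lesssim1$. The Gibbs state $\rho'$ of $H-V$ is maximally mixed on $S$, and $\kl{\rho'}\rho\le2\|V\|$. Let $q=2^{|S|}$, and let $\lambda_1,\dots,\lambda_q$ be the eigenvalues of the marginal of $\rho$ on $S$. Data processing gives
\[
\frac1q\sum_l\log\frac1{\lambda_l}\le2\|V\|+\log q.
\]
Every summand is nonnegative, so $\min_l\lambda_l\gtrsim1$. Hence $w:=\Tr\rho X^2\gtrsim1$. By Jensen's inequality,
\[
\|X\|_\K^2=\sum_{y,z}|X_{yz}|^2p_ze^{-(E_y-E_z)/2}\ge w\exp\Big(-\frac{\Tr\rho X[H,X]}{2w}\Big)\ge we^{-\|V\|/w}\gtrsim1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:comm}
Let $A$ be a Pauli operator on qubit $x$. With constants independent of $\sigma\in(0,1]$:
\begin{enumerate}
\item[(a)] $\sum_{b\sim A}\ip{O_{A,b}}{\ii[A,H_v]}_\K^2\gtrsim\sum_{b\sim A}v_b^2$ for all $v\in\R^m$.
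\item[(b)] $\|[A_0(\theta)-A,P_c]\|\lesssim\sqrt\sigma\,\Lambda^{-2\dist(x,\supp P_c)}$ for all $c$ and all $\|\theta\|_\infty\le\beta+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Distinct Pauli strings are orthogonal in the trace inner product, so $\|\sum_{b\sim A}v_bO_{A,b}\|^2\ge\sum_{b\sim A}v_b^2$. By Lemma~\ref{lem:faithful}, the KMS Gram matrix of these strings has least eigenvalue $\gtrsim1$. The claim follows because $\ii[A,H_v]=-2\sum_{b\sim A}v_bO_{A,b}$.

(b) Since $\|A_\theta(t)-A\|\lesssim|t|$, the commutator has norm $O(\sigma)$. By Theorem~\ref{thm:LR}, it also has norm $O(\Lambda^{-12\dist(x,\supp P_c)})$, uniformly in $\sigma\le1$. Take the geometric mean.
\end{proof}

\begin{lemma}\label{lem:complete}
If $\sigma$ is a small enough constant, then $\|Mv\|_2\gtrsim\|v\|_2$ for all $v$.
\end{lemma}
\begin{proof}
Assume $\|v\|_2=1$ and put $\Delta=H_v$. By \eqref{eq:filter} and cyclicity of the trace,
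\begin{equation}\label{eq:response}
\ip\Delta{Q_{A,b}}_\K=\ii\Tr\rho^{1/2}O_{A,b}\rho^{1/2}(A_0\Delta-\Delta A_0)=\ip{O_{A,b}}{\ii[A_0,\Delta]}_\K .
\end{equation}
Let $z$ be the vector of these numbers, indexed by the KMS tests. Every $P_b$ anticommutes with some $A$. So if $A_0$ is replaced by $A$, the resulting vector has norm $\gtrsim1$ by Lemma~\ref{lem:comm}(a). By Lemma~\ref{lem:comm}(b) and Fact~\ref{fact:schur}, this replacement moves the vector by $O(\sqrt\sigma)$. Neither constant depends on $\sigma$, so we can fix $\sigma$ such that $\|z\|_2\gtrsim1$.

Take $\wt\Delta$ from Lemma~\ref{lem:inner}(d). By \eqref{eq:jac}, $z_j=(Mv)_j+\ip{\wt\Delta-\Delta}{Q_j}_\B$. Lemma~\ref{lem:sound} then gives
\[
\|z\|_2\le\|Mv\|_2+O(\|\dot\Delta\|_\B).
\]
The stationarity tests control the last term. By Lemma~\ref{lem:inner}(c) and \eqref{eq:jac},
\[
\|\dot\Delta\|_\B^2=\sum_av_a\ip\Delta{Q_a}_\B\le\|Mv\|_2 .
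\]
Thus $1\lesssim\|Mv\|_2+\|Mv\|_2^{1/2}$, which proves the lemma.
\end{proof}

\subsection{Measuring All Tests on One Copy}

\begin{proof}[Proof of Theorem~\ref{thm:tester}]
Lemma~\ref{lem:complete} is the claim about $M$. We now construct the measurement.

Let $\bar r=\lceil\log_\Lambda N\rceil$. A \emph{shell} is a pair $\alpha=(j,r)$ with $0\le r\le\bar r$. Its operator is
\[
S_{j,0}=Q_j(\theta^{j,0}),\qquad S_{j,r}=Q_j(\theta^{j,r})-Q_j(\theta^{j,r-1})\quad(r\ge1),
\]
which is supported on $B_\alpha=B(x_j,r+1)$. By Lemma~\ref{lem:locality}, $\|S_\alpha\|\le w_r/2$, where $w_r=C_0\Lambda^{-10r}$ and $C_0$ is a large constant. The sum $\bar Q_j=\sum_{r\le\bar r}S_{j,r}$ satisfies $\|\bar Q_j-Q_j(\theta)\|\lesssim1/N$.

Mark each shell independently with probability $q_\alpha=c_0\Lambda^{-10r}$. A different shell $\alpha''=(j'',r'')$ \emph{blocks} $\alpha$ if $r''\ge r$ and $B_{\alpha''}$ meets $B_\alpha$. There are $O(\Lambda^{2r''})$ blockers of radius $r''$. So for a small constant $c_0$, the marking probabilities of the blockers of $\alpha$ sum to at most $1/2$. \emph{Select} $\alpha$ if it is marked and none of its blockers is marked. This has the known probability
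\[
\pi_\alpha=q_\alpha\prod_{\alpha''\text{ blocks }\alpha}(1-q_{\alpha''})\ge q_\alpha/2 .
\]
Selected shells have disjoint balls. On each, perform the two-outcome measurement $(I\pm S_\alpha/w_r)/2$, and record $o_\alpha=\pm w_r$. Output
\[
Y_j=\sum_{\alpha=(j,r)\text{ selected}}o_\alpha/\pi_\alpha .
\]

\emph{Proof of (1).} At most one shell of $j$ is selected, so $|Y_j|\le2C_0/c_0$.

\emph{Proof of (2).} We have $\E Y_j=\Tr\rho\bar Q_j=\Tr\rho Q_j(\theta)+O(1/N)$. Apply Corollary~\ref{cor:taylor}.

\emph{Proof of (3).} Let $L=\dist(x_j,x_{j'})$. We claim that
\begin{equation}\label{eq:second}
\E Y_jY_{j'}=\ip{\bar Q_j}{\bar Q_{j'}}_\rho+O(\Lambda^{-2L}).
\end{equation}
For $j=j'$ this follows from (1). For $j\ne j'$, expand both sides over pairs $\alpha=(j,r)$, $\alpha'=(j',r')$.

If the two balls meet, the pair contributes nothing on the left. In this case $r+r'\ge L-2$, so these pairs contribute $O(\Lambda^{-2L})$ in total on the right.

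If the balls are disjoint, both shells are selected with probability $\pi_\alpha\pi_{\alpha'}/\prod(1-q_{\alpha''})$, where the product runs over their common blockers. A common blocker has $L\le4(r''+1)$. The marking probabilities of the common blockers therefore sum to $O(\sum_{r''\ge L/4-1}\Lambda^{-8r''})=O(\Lambda^{-2L})$, and also to at most $1/2$. So the pair contributes $(1+O(\Lambda^{-2L}))\Tr\rho S_\alpha S_{\alpha'}$ on the left. Since $\sum_rw_r\lesssim1$, this proves \eqref{eq:second}.

By \eqref{eq:second} and Fact~\ref{fact:schur}, $\E(u^\top Y)^2\le\|\sum_ju_j\bar Q_j\|_\rho^2+O(\|u\|_2^2)$. Lemma~\ref{lem:locality} gives $\|\bar Q_j-Q_j(\theta^*)\|\lesssim1/N+\sum_b\Lambda^{-2r_{jb}}|e_b|$, and these bounds form a vector of norm $O(1+\|e\|_2)$. By Lemma~\ref{lem:sound} and Cauchy--Schwarz, $\|\sum_ju_j\bar Q_j\|_\rho\lesssim(1+\|e\|_2)\|u\|_2$. This proves (3).

\emph{Running time.} Truncate and discretize the integrals in \eqref{eq:filter}. Up to any inverse polynomial error, $S_\alpha$ becomes a linear combination of polynomially many products of Pauli strings and local Hamiltonian evolutions of at most logarithmic duration. The coefficients have total absolute value $O(1)$. Hamiltonian simulation and linear combinations of unitaries give a block encoding of $S_\alpha$, and hence a circuit for $e^{\ii tS_\alpha}$ \cite{GSLW19}. Phase estimation then returns an eigenvalue $\lambda$ to inverse polynomial accuracy. We clip $\lambda$ to $[-w_r,w_r]$ and output $\pm w_r$ with probability $(1\pm\lambda/w_r)/2$. The circuit acts only on $B_\alpha$ and ancillas. Since $w_r\ge1/\mathrm{poly}(N)$, time $\mathrm{poly}(N,1/\zeta)$ suffices for total error $\zeta$.
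\end{proof}

\section{Coefficient Recovery}\label{sec:coef}

\subsection{The Warm Start}

\begin{lemma}\label{lem:warm}
For every small enough constant $\eta>0$, polynomial time and $O_\eta(\log\frac m\delta)$ copies suffice to find $\theta_0$ and $W\in\R^{m\times J}$ such that, with probability $1-\delta/2$,
\[
\|\theta_0-\theta^*\|_\infty\le\eta,\qquad\|W\|\le C,\qquad\|I-WM\|\le C\eta .
\]
Here $C$ does not depend on $\eta$.
\end{lemma}
\begin{proof}
Take $\theta_0$ from Theorem~\ref{thm:CAN}, and let $r_0=\lceil\log_\Lambda(1/\eta)\rceil$. For $r_{jb}\le r_0$, use Fact~\ref{fact:local} to estimate $\Tr\rho\,(\partial_bQ_j)(\theta_0^{j,r_0})$ to accuracy $\eta\Lambda^{-2r_0}$, and call the result $\wh M_{jb}$. Set the other entries of $\wh M$ to zero.

For $r_{jb}\le r_0$, the second derivative bound of Lemma~\ref{lem:locality} gives
\[
|\wh M_{jb}-M_{jb}|\lesssim\eta\Lambda^{-2r_0}+\Lambda^{-3r_{jb}}\sum_c\Lambda^{-3r_{jc}}|(\theta_0^{j,r_0}-\theta^*)_c|\lesssim\eta\Lambda^{-2r_{jb}}.
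\]
For $r_{jb}>r_0$, the same final bound follows from the first derivative bound. Hence $\|\wh M-M\|\lesssim\eta$ by Fact~\ref{fact:schur}. For small $\eta$, Lemma~\ref{lem:complete} shows that the pseudoinverse $W$ of $\wh M$ is a left inverse of norm $O(1)$. Finally, $I-WM=W(\wh M-M)$.
\end{proof}

\subsection{Analysis of the Iteration}

From now on we condition on a successful warm start and assume that the tester is implemented exactly. We take $\eta\le1/3$ and $C_*\ge1$, so $N\ge m$. Define
\[
e_s=\theta_s-\theta^*,\qquad T=I-WM,\qquad\xi_s=\bar Y_s-\E[\bar Y_s\mid\theta_{s-1}],\qquad h_s=2^{R-s}.
\]
Then $N_s=\ell N/h_s$. The projection keeps $\|e_s\|_\infty\le3\eta$, and it fixes every point within $\ell_\infty$ distance $\eta$ of $\theta^*$. By Theorem~\ref{thm:tester}(2),
\begin{equation}\label{eq:rec}
\theta_s=\Pi(\theta^*+Te_{s-1}-W\xi_s+z_s),\qquad\|z_s\|_2\le C_1\big(\|e_{s-1}\|_4^2+\sqrt m/N\big),
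\end{equation}
where $C_1$ does not depend on $\eta$. We now fix $\eta$ so small that
\[
\|T\|+6C_1\eta\le\kappa:=1/32 .
\]

\begin{lemma}\label{lem:l2}
There is a constant $C_2$ such that, with probability at least $1-2e^{-\ell}$, we have $\|e_s\|_2\le C_2h_s\sqrt{m/N}$ for all $0\le s\le R$.
\end{lemma}
\begin{proof}
Each outcome has Euclidean norm $O(\sqrt m)$. By a second moment bound and McDiarmid's inequality, with probability $1-e^{-(\ell+R-s)}$,
\[
\|\xi_s\|_2\lesssim\sqrt{m(\ell+R-s)/N_s}\lesssim h_s\sqrt{m/N}.
\]
Take a union bound over $s$. The projection is a contraction and $\|e_{s-1}\|_4^2\le3\eta\|e_{s-1}\|_2$, so \eqref{eq:rec} gives
\[
\|e_s\|_2\le\kappa\|e_{s-1}\|_2+O(h_s\sqrt{m/N}).
\]
The claim follows by induction, since $h_{s-1}=2h_s$ and $\|e_0\|_2\le\sqrt m\le h_0\sqrt{m/N}$.
\end{proof}

Next we isolate the centered part of the error. Let $\chi_s$ be the indicator of $\|e_{s-1}\|_2\le2C_2h_s$. It is determined before round $s$, and every $\chi_s$ equals $1$ on the event of Lemma~\ref{lem:l2}. By Theorem~\ref{thm:tester}(3), each outcome $Y$ of round $s$ satisfies
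\begin{equation}\label{eq:cov}
\chi_s\operatorname{Cov}(Y\mid\theta_{s-1})\preceq O(h_s^2)\,I .
\end{equation}
Define
\[
g_s=-\sum_{s'=1}^s\chi_{s'}T^{s-s'}W\xi_{s'},\qquad f_s=e_s-g_s .
\]

\begin{lemma}\label{lem:moment}
For every $s$ and every coordinate $a$, $\|(g_s)_a\|_{L^{4\ell}}\lesssim h_s^2/\sqrt N$.
\end{lemma}
\begin{proof}
Condition on the rounds before $s'$. The $a$th coordinate of $\chi_{s'}T^{s-s'}W\xi_{s'}$ is then an average of $N_{s'}$ independent centered variables. They are bounded by $O(\kappa^{s-s'}\sqrt m)$, and by \eqref{eq:cov} their standard deviation is $O(\kappa^{s-s'}h_{s'})$. By Bernstein's inequality, the $L^{4\ell}$ norm of the average is
\[
\lesssim\kappa^{s-s'}\Big(h_{s'}\sqrt{\ell/N_{s'}}+\ell\sqrt m/N_{s'}\Big)\lesssim\kappa^{s-s'}\frac{h_{s'}^2}{\sqrt N}=(4\kappa)^{s-s'}\frac{h_s^2}{\sqrt N}.
\]
Sum over $s'$.
\end{proof}

\begin{lemma}\label{lem:bias}
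With probability at least $1-3e^{-\ell}$, the event of Lemma~\ref{lem:l2} holds and $\|f_R\|_2\lesssim\sqrt m/N$.
\end{lemma}
\begin{proof}
On the event of Lemma~\ref{lem:l2}, $g_s=Tg_{s-1}-W\xi_s$. So \eqref{eq:rec} reads $\theta_s=\Pi(\theta^*+g_s+Tf_{s-1}+z_s)$, and
\[
\|f_s\|_2\le\|\Pi(\theta^*+g_s)-(\theta^*+g_s)\|_2+\|T\|\|f_{s-1}\|_2+\|z_s\|_2 .
\]
The first term is at most $\|g_s\|_4^2/\eta$, because $\max(|x|-\eta,0)\le x^2/\eta$ for real $x$.

If real numbers satisfy $e=g+f$ and $|e|\le3\eta$, then $e^2\le4g^2+6\eta|f|$, as one sees by comparing $|f|$ with $|g|$. Hence $\|e_{s-1}\|_4^2\le4\|g_{s-1}\|_4^2+6\eta\|f_{s-1}\|_2$, and
\[
\|f_s\|_2\le\kappa\|f_{s-1}\|_2+O\big(\|g_s\|_4^2+\|g_{s-1}\|_4^2+\sqrt m/N\big).
\]
Since $\kappa^R\|f_0\|_2\le\sqrt m/N$, iterating gives
\[
\|f_R\|_2\lesssim\sqrt m/N+\Gamma,\qquad\text{where }\Gamma=\sum_{s=1}^R\kappa^{R-s}\|g_s\|_4^2 .
\]
By Lemma~\ref{lem:moment} and Minkowski's inequality, $\sum_a(g_s)_a^4$ has $L^\ell$ norm $O(mh_s^8/N^2)$. Therefore
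\[
\|\Gamma\|_{L^{2\ell}}\lesssim\sum_s(16\kappa)^{R-s}\sqrt m/N\lesssim\sqrt m/N .
\]
By Markov's inequality, $\Gamma\lesssim\sqrt m/N$ except with probability $e^{-2\ell}$.
\end{proof}

\section{State Recovery}\label{sec:state}

\subsection{Relative Entropy of a Centered Perturbation}

The next lemma holds for every Hamiltonian $H$. Its exponential moment estimate is the method of Ahlswede and Winter \cite{AW02}. We start that method from $\log\rho$, so that no dimension factor appears.

\begin{lemma}\label{lem:entropy}
Let $G=\sum_cZ_c$ be a finite sum of Hermitian martingale differences. Suppose $\|Z_c\|\le\mu$ and $\E[Z_c^2\mid\mathrm{past}]\preceq v_cI$, where the $v_c$ are deterministic and $\sum_cv_c\le\mu$. Let $\ell\ge1$ satisfy $\mu\ell\le1/16$. Then with probability $1-e^{-\ell}$, for every Hermitian $F$, the Gibbs state $\rho'$ of $H+G+F$ satisfies
\[
\kl\rho{\rho'}+\kl{\rho'}\rho\le O(\mu\ell)+4\|F\| .
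\]
\end{lemma}
\begin{proof}
Let $\Phi(X)=\log\Tr e^{\log\rho-X}+\Tr\rho X$, which is convex and nonnegative. Put $\Delta=G+F$ and $\psi(t)=\Phi(t\Delta)$. The sum of the two relative entropies equals
\[
\Tr(\rho-\rho')\Delta=\psi'(1)\le\psi(2)-\psi(1)\le\Phi(2\Delta)\le\Phi(2G)+4\|F\| .
\]
Let $\nu$ be the measure of Theorem~\ref{thm:stahl} for $X=\log\rho$. The value and derivative at $t=0$ show that $\nu$ is a probability measure with mean $\Tr\rho G$. Using $\log y\le y-1$, the linear term cancels:
\begin{equation}\label{eq:cancel}
\Phi(2G)\le\int(e^{-2x}-1+2x)\,d\nu(x)\le2\int x^2e^{2|x|}\,d\nu(x).
\end{equation}

Set $t=\sqrt{\ell/\mu}$, so $t\mu\le1/4$ and $t\ge4\ell$. Since $e^y\le1+y+y^2$ for $|y|\le1$, we have $\E[e^{\pm tZ_c}\mid\mathrm{past}]\preceq e^{t^2v_c}I$. If the Hermitian matrix $X$ is determined by the past, Golden--Thompson gives
\[
\E[\Tr e^{X\pm tZ_c}\mid\mathrm{past}]\le e^{t^2v_c}\Tr e^X .
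\]
By induction, $\E\Tr e^{\log\rho\pm tG}\le e^{t^2\mu}=e^\ell$. So with probability $1-e^{-\ell}$, we have $\int\cosh(tx)\,d\nu\le e^{2\ell}$.

On this event, $y=\max(t|x|-2\ell,0)$ satisfies $\nu(y>s)\le2e^{-s}$ for all $s\ge0$. Moreover,
\[
x^2e^{2|x|}\le t^{-2}(2\ell+y)^2e^{1+y/2}.
\]
Thus the right side of \eqref{eq:cancel} is $O(\ell^2/t^2)=O(\mu\ell)$.
\end{proof}

\subsection{Learning Gibbs States}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use two bounds. First, $\|H_v\|\le\sqrt m\|v\|_2$ for every $v$. Second, for a random vector $v$,
\begin{equation}\label{eq:matvar}
\E\,vv^\top\preceq\lambda I\quad\Longrightarrow\quad\E H_v^2\preceq\lambda mI .
\end{equation}
To see this, write $\lambda I-\E\,vv^\top=\sum_lu_lu_l^\top$. Since $P_a^2=I$, we get $\lambda mI-\E H_v^2=\sum_lH_{u_l}^2\succeq0$.

Now $H_{\wh\theta}=H+G+F$, where $G=H_{g_R}$ and $F=H_{f_R}$. The operator $G$ is a sum of martingale differences, one for each copy. A copy in round $s$ with outcome $Y$ contributes
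\[
Z=-\frac{\chi_s}{N_s}H_v,\qquad v=T^{R-s}W\big(Y-\E[Y\mid\theta_{s-1}]\big).
\]
By Theorem~\ref{thm:tester}(1), \eqref{eq:cov} and \eqref{eq:matvar},
\[
\|Z\|\lesssim\frac{\kappa^{R-s}m}{N_s}\le\frac m{\ell N},\qquad
\E[Z^2\mid\mathrm{past}]\preceq O\Big(\frac{\kappa^{2(R-s)}h_s^2m}{N_s^2}\Big)I .
\]
Summed over all copies, the variance bounds total $O(\sum_s(8\kappa^2)^{R-s}\frac m{\ell N})=O(\frac m{\ell N})$. So Lemma~\ref{lem:entropy} applies with $\mu=O(\frac m{\ell N})$ once $C_*$ is large. Lemma~\ref{lem:bias} gives $\|F\|\lesssim m/N$, and Lemma~\ref{lem:l2} gives $\|e_R\|_2^2\lesssim m/N$. Both quantities in the theorem are therefore $O(m/N)$, which is at most $\eps$ for large $C_*$.

The failure probability is at most $\delta/2+4e^{-\ell}\le0.9\delta$. The iteration uses fewer than $2\ell N$ copies, so implementing each measurement to error $\delta/(20\ell N)$ adds at most $0.1\delta$. Rounding the iterates to inverse polynomial precision is absorbed by the term $\sqrt m/N$ in \eqref{eq:rec}. The total number of copies is $O(\ell N+\log\frac m\delta)=O(\frac m\eps\log\frac1\delta)$. The trace norm bound follows from Pinsker's inequality, with $\eps^2$ in place of $\eps$.
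\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coef}]
The $\ell_2$ bound is part of Theorem~\ref{thm:main}. For the $\ell_\infty$ bound, run the algorithm with $\ell=\lceil\log(20m/\delta)\rceil$ and with $N$ the least power of two above $C_*(m+\eps^{-2})$. By Lemma~\ref{lem:moment}, Markov's inequality and a union bound, $\|g_R\|_\infty\lesssim N^{-1/2}$ except with probability $me^{-4\ell}$. By Lemma~\ref{lem:bias}, $\|f_R\|_\infty\lesssim\sqrt m/N\le N^{-1/2}$. Hence $\|e_R\|_\infty\le\eps$ for large $C_*$.
\end{proof}

\section{Lower Bound for State Recovery}\label{sec:lower}

The argument is the standard one for product distributions, by Assouad's method.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Greedily choose $m'\ge m/(kd)$ terms with disjoint supports, and set all other coefficients to zero. Let $\tau=C'\eps/\sqrt{m'}$ for a large constant $C'$. For $z\in\{\pm1\}^{m'}$, consider the state
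\[
2^{-n}\prod_a(I+\tau z_aP_a).
\]
For small $\eps$, this is a Gibbs state with coefficients bounded by $\beta$. Measuring the chosen terms yields the product distribution $p_z$ on $\{\pm1\}^{m'}$ with means $\tau z_a$. Conversely, one sample of $p_z$ yields one copy of the state: prepare the maximally mixed state on the corresponding joint eigenspace. So a learner that uses $N$ copies gives an estimate of $p_z$ within total variation $\eps$ from $N$ samples.

Let $p_{\wh z}$ be the member of the family closest to this estimate. With probability $2/3$, it is within $2\eps$ of $p_z$. If $z$ and $\wh z$ differ in $s$ places, their distributions are at the same distance as $\mathrm{Bin}(s,\frac{1+\tau}2)$ and $\mathrm{Bin}(s,\frac{1-\tau}2)$, which is $\Theta(\min(1,\tau\sqrt s))$. For large $C'$ and small $\eps$, success therefore implies $s\le m'/10$. So the expected fraction of wrong signs is at most $2/5$.

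On the other hand, if $z$ is uniform, any guess of $z_a$ from $N$ samples is wrong with probability at least $1/2-O(\tau\sqrt N)$. Hence $N\gtrsim\tau^{-2}\gtrsim m/\eps^2$.
\end{proof}

\appendix
\section{Proofs of Background}\label{app:background}

\begin{proof}[Proof of Theorem~\ref{thm:CAN}, following \cite{CAN25}]
Here the filter width $\sigma$ is a separate constant that depends on $\eta$. Write $\tau_t^\theta X=e^{\ii H_\theta t}Xe^{-\ii H_\theta t}$. Let $\phi(t)=\frac\pi2\operatorname{sech}^2(\pi t)$, which satisfies $\int\phi(t)e^{-\ii xt}dt=\frac x{2\sinh(x/2)}$. Fix $b\sim A$ and put $O=O_{A,b}$. For $\theta,\theta'\in[-\beta,\beta]^m$, define the observable
\[
U_{A,b}(\theta,\theta')=\ii\int\phi(t)\Big(\tau_t^{\theta'}O\cdot\tau_t^\theta A_-(\theta)-\tau_t^\theta A_+(\theta)\cdot\tau_t^{\theta'}O\Big)dt .
\]
Decompose $A_0(\theta)=\sum_\nu X_\nu$ with $[H_\theta,X_\nu]=\nu X_\nu$, and then $X_\nu=\sum_\omega X_{\nu\omega}$ with $[H,X_{\nu\omega}]=\omega X_{\nu\omega}$. Extend $\ip\cdot\cdot_\K$ bilinearly. Since $\rho^{1/2}X_{\nu\omega}=e^{-\omega/2}X_{\nu\omega}\rho^{1/2}$,
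\begin{align*}
\Tr\rho\,U_{A,b}(\theta,\theta^*)&=\ii\sum_{\nu,\omega}2\sinh\Big(\frac{\omega-\nu}2\Big)\ip O{X_{\nu\omega}}_\K\int\phi(t)e^{-\ii(\omega-\nu)t}dt\\
&=\ip O{\ii[H-H_\theta,A_0(\theta)]}_\K .
\end{align*}
Both parts of Lemma~\ref{lem:comm} now give
\begin{equation}\label{eq:ident}
\max_{b\sim A}|\theta_b-\theta_b^*|\lesssim\sqrt\sigma+\max_{b\sim A}|\Tr\rho\,U_{A,b}(\theta,\theta^*)|,
\end{equation}
with a constant independent of $\sigma$. Also, $\rho A_+=A_-\rho$ implies $\Tr\rho\,U_{A,b}(\theta^*,\theta')=0$ for every $\theta'$.

Fix $\sigma$ and a constant $\zeta>0$. Cut off the time integrals at a large constant and apply \eqref{eq:duhamel}, which extends to $O$ by the product rule. This shows that $U_{A,b}$ changes by at most $\zeta$ in norm if we truncate either or both arguments at a large constant radius around $A$ and round them to a fine constant grid. There are $O(1)$ grid points for each $A$. Use Fact~\ref{fact:local} to estimate the means of $U_{A,b}$ at all pairs of grid points to accuracy $\zeta$.

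For each $A$, choose a grid point $\theta$ whose estimates have absolute value at most $2\zeta$ for all grid points $\theta'$ and all $b\sim A$. The rounding of $\theta^*$ qualifies. Any qualifying point has $|\Tr\rho\,U_{A,b}(\theta,\theta^*)|\le4\zeta$ for all $b\sim A$. By \eqref{eq:ident}, its coordinates $b\sim A$ are accurate to $O(\sqrt\sigma+\zeta)$, which is at most $\eta$ for small $\sigma$ and $\zeta$. Every $b$ satisfies $b\sim A$ for some $A$, so this estimates all coefficients.
\end{proof}

\begin{thebibliography}{GSLW19}
\bibitem[AA24]{AA24} A. Anshu and S. Arunachalam. A survey on the complexity of learning quantum states. \emph{Nature Reviews Physics}, 2024.
\bibitem[AAKS21]{AAKS21} A. Anshu, S. Arunachalam, T. Kuwahara and M. Soleimanifar. Sample-efficient learning of interacting quantum systems. \emph{Nature Physics}, 2021.
\bibitem[AW02]{AW02} R. Ahlswede and A. Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inform. Theory}, 2002.
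\bibitem[BAL19]{BAL19} E. Bairey, I. Arad and N. H. Lindner. Learning a local Hamiltonian from local measurements. \emph{Phys. Rev. Lett.}, 2019.
\bibitem[BGPV21]{BGPV21} A. Bhattacharyya, S. Gayen, E. Price and N. V. Vinodchandran. Near-optimal learning of tree-structured distributions by Chow-Liu. \emph{STOC}, 2021. arXiv:2011.04144.
\bibitem[BLMT24]{BLMT24} A. Bakshi, A. Liu, A. Moitra and E. Tang. Learning quantum Hamiltonians at any temperature in polynomial time. \emph{STOC}, 2024.
\bibitem[CAN25]{CAN25} C.-F. Chen, A. Anshu and Q. T. Nguyen. Learning quantum Gibbs states locally and efficiently. arXiv:2504.02706, 2025.
\bibitem[DKY25]{DKY25} C. Daskalakis, V. Kandiros and R. Yao. Estimating Ising models in total variation distance. arXiv:2511.21008, 2025.
\bibitem[DLS78]{DLS78} F. J. Dyson, E. H. Lieb and B. Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.}, 1978.
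\bibitem[DP21]{DP21} C. Daskalakis and Q. Pan. Sample-optimal and efficient learning of tree Ising models. \emph{STOC}, 2021.
\bibitem[GSLW19]{GSLW19} A. Gily\'en, Y. Su, G. H. Low and N. Wiebe. Quantum singular value transformation and beyond. \emph{STOC}, 2019.
\bibitem[Has10]{Has10} M. B. Hastings. Locality in quantum systems. Les Houches lecture notes, arXiv:1008.5137, 2010.
\bibitem[HKT22]{HKT22} J. Haah, R. Kothari and E. Tang. Optimal learning of quantum Hamiltonians from high-temperature Gibbs states. \emph{FOCS}, 2022.
\bibitem[Nar24]{Nar24} S. Narayanan. Improved algorithms for learning quantum Hamiltonians, via flat polynomials. arXiv:2407.04540, 2024.
\bibitem[QR19]{QR19} X.-L. Qi and D. Ranard. Determining a local Hamiltonian from a single eigenstate. \emph{Quantum}, 2019.
\bibitem[RF24]{RF24} C. Rouz\'e and D. Stilck Fran\c{c}a. Learning quantum many-body systems from a few copies. \emph{Quantum}, 2024.
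\bibitem[RG15]{RG15} C.-H. Rhee and P. W. Glynn. Unbiased estimation with square root convergence for SDE models. \emph{Operations Research}, 2015.
\bibitem[Sta13]{Sta13} H. R. Stahl. Proof of the BMV conjecture. \emph{Acta Mathematica}, 2013.
\bibitem[VMLC16]{VMLC16} M. Vuffray, S. Misra, A. Y. Lokhov and M. Chertkov. Interaction screening: Efficient and sample-optimal learning of Ising models. \emph{NIPS}, 2016.
\end{thebibliography}

\end{document}
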